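\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\ba}{\mathbf{a}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
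\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Sharp Error Exponent for Prime Conductors of Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite group $G$ generated by a conjugacy class $R$, and a prime power $q>(3|R|)^6$ coprime to $|G|$, we count the regular $G$-extensions of $\F_q(t)$ ramified at a single place, of degree $n$ and type $R$, with error term $O((3|R|)^nq^{5n/6})$. Ellenberg and Shusterman obtained the main term, with an unspecified exponent and an unspecified lower bound on $q$, both depending on $G$. Our exponent $5/6$ is best possible: for cubic function fields of prime discriminant we find an explicit negative secondary term of order $q^{5n/6}/n$. We also count minimally ramified extensions for arbitrary finite groups, and bound sums of the M\"obius function over conductors with exponent $3/4$.

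The main input is a vanishing line, with two different slopes, for the homology of braid groups with coefficients in tensor powers of a Yetter--Drinfeld module. Other inputs are the stable homology computations of Landesman--Levy and a sieve for binary cubic forms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homological Stability}

When a counting problem over $\F_q(t)$ is solved by homological stability, the stable range determines the error term: stability in degrees $i<\sigma n$ leads, for large $q$, to an error of about $q^{(1-\sigma/2)n}$. For Hurwitz spaces, stability was proved in \cite{EVW} under a nonsplitting hypothesis, and in general by Landesman and Levy \cite{LL1,LL2}, who also found the stable homology. The slopes $\sigma$ in these works depend on the group. Ma \cite{Ma1,Ma2} showed how to approach the best slope in a given example by finite computations. For transpositions in $S_3$ he reaches $9/29$, and expects the truth to be $1/3$.

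Questions about the factorization of the branch locus call for coefficients in representations of symmetric groups. These are studied in \cite{HMW}, in \cite[Theorem 1.3.5]{LL2}, and by Ellenberg and Shusterman \cite{ES}. To detect primes one needs all the exterior powers of the permutation representation $\Perm_n$. We obtain for them a stable range whose slope does not depend on the group, and which grows with the exterior power.

Let $G$ be a nontrivial finite group, and let $R=R_1\sqcup\dots\sqcup R_k$ be a union of nontrivial conjugacy classes that generates $G$. For $\bn=(n_1,\dots,n_k)$ and $\bmm=(m_1,\dots,m_k)$ with $0\le m_j\le n_j$ we write
\[
n=\sum_j n_j,\qquad m=\sum_jm_j,\qquad n_{\min}=\min_j n_j .
\]
Let $\Conf^{\bn}$ be the space of configurations in the affine line with $n_j$ points of color $j$. The braid group $B_n$ acts on the tuples in $R^n$ that generate $G$ and have $n_j$ entries in $R_j$. This defines a finite cover $\CHur^{\bn}\to\Conf^{\bn}(\C)$. Let $\Lambda^{\bmm}$ be the local system given by the rational representation $\boxtimes_j\wedge^{m_j}\Perm_{n_j}$ of $\prod_jS_{n_j}$.

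\begin{thm}\label{Stability}
For every $\epsilon>0$ there is a constant $C=C(G,\epsilon)$ such that for every connected component $Z$ of $\CHur^{\bn}$, the map $H_i(Z,\Lambda^{\bmm})\to H_i(\Conf^{\bn}(\C),\Lambda^{\bmm})$ is an isomorphism whenever
\[
i<\Big(\frac13-\epsilon\Big)n_{\min}+\frac m6-C .
\]
Moreover, $H_i(Z,\Lambda^{\bmm})=0$ whenever $i<(\frac12-\epsilon)m-C$.
\end{thm}

The term $m/6$ will show that the large divisors of conductors contribute less than $q^{5n/6}$ to a count of primes. This is what makes a secondary term visible.

\subsection{Arithmetic Applications}

Let $q$ be a prime power coprime to $|G|$, such that each $R_j$ is closed under $q$th powers. As in \cite{ES}, let $\cE_q^R(G;\bn)$ be the set of regular Galois extensions $L/\F_q(t)$, with an isomorphism $\Gal(L/\F_q(t))\cong G$, that satisfy the following conditions. (Generators of the tame inertia groups are fixed once and for all.)
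\begin{itemize}
\item The place $\infty$ splits completely in $L$.
\item The inertia generator at each ramified place maps to $R$.
\item The product $f_{L,j}$ of the monic irreducible polynomials whose inertia generator maps to $R_j$ has degree $n_j$.
\end{itemize}
The conductor of $L$ is $f_L=f_{L,1}\cdots f_{L,k}$. These extensions are the $\F_q$-points of a Hurwitz scheme $\mathsf{Hur}^{\bn}_{G,R}$. We denote by $c(\bn)$ the number of its geometric components that are defined over $\F_q$. Implied constants may depend on $G$, $q$, and $\epsilon$.

\subsubsection{Irreducible Polynomials}

Let $\cP_q^R(G;\bn)$ be the set of $L\in\cE_q^R(G;\bn)$ for which every $f_{L,j}$ is irreducible. The problem of counting such extensions goes back to Boston and Markin \cite{BM}. For $k=1$, \cite[Theorem 1.2.3]{ES} gives an asymptotic with some power saving, once $q$ is large enough in terms of $|G|$. Neither the saving nor the bound on $q$ is made explicit there.

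\begin{thm}\label{Main}
Suppose that $q>(3|R|)^6$, and put $\eta=3|R|q^{-1/6}<1$. For positive integers $n_1,\dots,n_k$ we have
\begin{align*}
\#\cP_q^R(G;\bn)&=\frac{q^n}{n_1\cdots n_k}\big(c(\bn)+O(\eta^{n_{\min}})\big),\\
\#\cE_q^R(G;\bn)&=c(\bn)\cdot\#\Conf^{\bn}(\F_q)+O(q^n\eta^{n_{\min}}).
\end{align*}
In particular, if $R$ is a single conjugacy class then
\begin{equation}\label{OneClass}
\#\{L\in\cE_q^R(G;n): f_L\text{ is irreducible}\}=\frac{q}{(q-1)n}\#\cE_q^R(G;n)+O\big((3|R|)^nq^{5n/6}\big).
\end{equation}
\end{thm}

For $\epsilon<1/6$ the error in \eqref{OneClass} is thus $O(q^{(5/6+\epsilon)n})$ as soon as $q\ge(3|R|)^{1/\epsilon}$.

No relation between the $n_j$ is assumed. As $n_{\min}\to\infty$, the ratio $\#\Conf^{\bn}(\F_q)/q^n$ tends to $\prod_P(1+k/|P|)(1-1/|P|)^k$, where $P$ ranges over monic irreducibles and $|P|=q^{\deg P}$. So Theorem~\ref{Main} also gives the first part of \cite[Conjecture 1.9]{Sh} in the explicit range $q>(3|R|)^6$.

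\subsubsection{A Secondary Term}

The count of cubic fields of discriminant up to $X$ has a secondary term of order $X^{5/6}$. Over $\Q$ this was conjectured in \cite{Ro} and proved in \cite{BST,TT}; over $\F_q(t)$ see \cite{Zh,Ku,Ah}. We show that such a term persists when the discriminant is required to be prime.

\begin{thm}\label{Cubic}
There are absolute constants $q_0$ and $\theta_0>0$ with the following property. Let $R$ be the class of transpositions in $S_3$, and let $q\ge q_0$ be coprime to $6$. For even $n$ we have
\[
\#\cP_q^R(S_3;n)=\frac{q^n}{n}-\gamma_n\frac{q^{\,n-\lfloor (n+2)/6\rfloor}}{n}+O\big(q^{(5/6-\theta_0)n}\big),
\]
where $\gamma_n=2$ if $6\mid n$ and $\gamma_n=1$ otherwise. Moreover, the error in \eqref{OneClass} has absolute value $\gg q^{5n/6}/n$ for infinitely many $n$.
\end{thm}

Hence the exponent $5/6$ in \eqref{OneClass} cannot be lowered, even at the cost of enlarging the constant $3|R|$ and the lower bound on $q$.

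\subsubsection{The M\"obius Function}

The exponent obtained for M\"obius sums in \cite[Theorem 1.2.4 and Section 6]{ES} is $1-\frac1{2d+4}$, where $1\le d\le|R|$ depends on $R$. See \cite{Ma1} for further work on these and related character sums. The following exponent is smaller for every $d$.

\begin{thm}\label{Mobius}
For every $\epsilon>0$ we have
\[
\sum_{L\in\cE_q^R(G;\bn)}\mu(f_L)\ll(2|R|)^nq^{(3/4+\epsilon)n}.
\]
\end{thm}

\begin{rem}
The conjecture in \cite{Sh} is made for all $q$ coprime to $|G|$, and we do not prove it for small $q$. Nor do we remove the factor $(3|R|)^n$ from \eqref{OneClass}. Both limitations come from bounding unstable Betti numbers by numbers of cells. Our implied constants come from a compactness argument and are not explicit.
\end{rem}

\subsection{From Topology to Arithmetic}

From \cite{ES} we take the idea of treating all the $\Lambda^{\bmm}$ together, by means of a braided vector space with an unmarked generator $x_g$ and a marked generator $y_g$ for each $g\in R$. By \cite{ETW}, the resulting homology is the cohomology of a coalgebra. We show that in the unstable homology each $x_g$ costs at least $1/3$ of a homological degree, and each $y_g$ costs at least $1/2$.

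If this failed, a limit along the worst slope would produce an acyclic complex that satisfies a vanishing line. We truncate that complex repeatedly, in the manner of a Harder--Narasimhan filtration (compare \cite{Br}), so that the generators act as zero one after another. The numbers $1/3$ and $1/2$ are the thresholds for this process to continue, and an acyclic complex of this kind on which all the generators act as zero must vanish. The statement we obtain is in the spirit of Adams's vanishing theorem \cite{Ad}; see \cite{RW} for the relation between such theorems and homological stability.

In Section~\ref{s:vanishing} we prove the vanishing theorem, which is purely algebraic. In Section~\ref{s:hurwitz} we combine it with the work of Landesman--Levy to get Theorem~\ref{Stability}. Theorems~\ref{Main} and~\ref{Mobius} are deduced in Section~\ref{s:primes}, and Theorem~\ref{Cubic} is proved in Section~\ref{s:cubic}.

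\section{Homological Vanishing}\label{s:vanishing}

\subsection{Complexes of Comodules}

Let $\kappa$ be a field of characteristic $0$, and let $\Gamma$ be a finite group of exponent $e$. A Yetter--Drinfeld module is a $\Gamma$-graded representation of $\Gamma$ with $|\gamma v|=\gamma|v|\gamma^{-1}$, where $|v|\in\Gamma$ is the degree of a homogeneous vector $v$. Let $W=W_+\oplus W_-$ be a sum of two finite-dimensional Yetter--Drinfeld modules, with a homogeneous basis $\cB=\cB_+\sqcup\cB_-$. We assume that
\begin{equation}\label{Fermion}
|v|\cdot v=v\qquad\text{for every }v\in\cB_- .
\end{equation}
The tensor algebra $T=\bigoplus_pT_p$ of $W$ is a connected coalgebra, with
\begin{equation}\label{Coproduct}
\Delta(v)=v\otimes1+1\otimes v\quad(v\in W),\qquad \Delta(ab)=\sum a'\,(|a''|\cdot b')\otimes a''b'' .
\end{equation}
It is bigraded by the numbers $(a,m)$ of letters from $W_+$ and from $W_-$. We call such a grading a weight grading. We will also use weights in $\mathbb R$ and in $\Z^{2k}$; the constructions below apply to any of these, and commute with coarsening of the weights.

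In this section a \emph{complex} is a cochain complex $X$, possibly unbounded, of cofree weight-graded left $T$-comodules. Writing $\delta$ for the coaction, we have $X\cong T\otimes U$ termwise, where $U=\{x:\delta x=1\otimes x\}$ is the socle. We put
\[
\HH^s(X)=H^s(U).
\]
This is to be distinguished from $H^s(X)$. We call $X$ \emph{acyclic} if $H^*(X)=0$. The subcomplexes $F_pX=\delta^{-1}(T_{\le p}\otimes X)$ exhaust $X$, and
\begin{equation}\label{Filtration}
F_0X=U,\qquad H^*(F_pX/F_{p-1}X)=T_p\otimes\HH(X).
\end{equation}

Since $T$ is connected, the cofree comodules are the injective ones. So short exact sequences of complexes give triangles in the homotopy category $\mathcal K$ of complexes. By \cite[Section 2]{Kr}, the homotopy category of injectives of a locally noetherian Grothendieck category is compactly generated by the injective resolutions of the noetherian objects. In particular $\mathcal K$ is compactly generated, and $X=0$ in $\mathcal K$ if and only if $\HH(X)=0$.

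The boundary map for $F_0X\subset F_1X$ is an action $W\otimes\HH^s(X)\to\HH^{s+1}(X)$, given by $v\cdot[u]=[d(v\otimes u)]$. Applying $d^2=0$ to $vw\otimes u$ shows that, as operators on $\HH(X)$,
\begin{equation}\label{Relation}
vw=-(|v|\cdot w)\,v .
\end{equation}

Let $L$ be a comodule with a $\Gamma$-grading respected by the coaction. By \eqref{Coproduct}, the formula
\[
\delta(\ell\otimes x)=\sum\ell_{-1}\,(|\ell_0|\cdot x_{-1})\otimes\ell_0\otimes x_0
\]
makes $L\otimes X$ a complex of comodules. If $L$ is a line, then $L\otimes-$ shifts the weights and twists by an automorphism of $T$, so it is an autoequivalence of $\mathcal K$. In general $L$ is filtered by lines, so the terms of $L\otimes X$ are again cofree.

For $v\in\cB$ let $L_v=\kappa1\oplus\kappa v\subset T$, let $\langle v\rangle=L_v/\kappa$, and put $\Sigma_vX=\langle v\rangle\otimes X[-1]$. We get a triangle, natural in $X$,
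\begin{equation}\label{Triangle}
\Sigma_vX\xrightarrow{\ \xi_v\ }X\longrightarrow L_v\otimes X\longrightarrow\langle v\rangle\otimes X .
\end{equation}
For $u\in U$, the element $v\otimes u-1\otimes(v\otimes u)$ lies in the socle of $L_v\otimes X$. It follows that $\xi_v$ induces multiplication by $\pm v$ on $\HH(X)$.

The functor $\Sigma_v^e$ merely shifts weight and degree. Let $X/v^e$ be the cone of
\[
\xi_v\circ\Sigma_v\xi_v\circ\dots\circ\Sigma_v^{e-1}\xi_v\colon\Sigma_v^eX\to X .
\]
There is an exact sequence, compatible up to sign with the action of $W$,
\begin{equation}\label{ConeSequence}
0\to\HH(X)/v^e\HH(X)\to\HH(X/v^e)\to\ker\big(v^e|_{\HH(X)}\big)\to0 .
\end{equation}
The surjection lowers the degree by $e-1$ and the weight by that of $v^e$.

We call a bigraded complex $X$ \emph{admissible} if $H^s(X)=0$ for all large $s$, and $\HH^s(X)_{a,m}=0$ unless $a,m\ge0$ and $0\le s\le a+m$. If $X$ is admissible, so is $X/v^e$.

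\begin{thm}\label{Vanishing}
Let $X$ be an admissible complex such that every $v\in\cB$ acts locally nilpotently on $\HH(X)$. Then for every $\epsilon>0$ there is a constant $C$ such that $\HH^s(X)_{a,m}=0$ whenever
\[
s>\Big(\frac23+\epsilon\Big)a+\Big(\frac12+\epsilon\Big)m+C .
\]
\end{thm}

\subsection{Acyclic Complexes}

In this subsection the weights are real. We give $W_\pm$ the weight $t_\pm$, where
\[
t_+>\tfrac23,\qquad t_+\ge t_->\tfrac12,
\]
and we write $t_v$ for the weight of $v\in\cB$. The \emph{phases} of $X$ are the numbers $t-s$ for which $\HH^s(X)_t\ne0$. The shift $[1]$ adds $1$ to the phases, and $\Sigma_v$ adds $t_v-1$. We call $X$ \emph{torsion} if each element of $\HH(X)$ is annihilated by all sufficiently long words in $\cB$. Since $\cB$ is finite, this property is preserved by extensions. It is also preserved by direct sums, shifts, and tensoring with lines.

\begin{lem}\label{Koszul}
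If $X\ne0$ is acyclic and its phases are bounded below, then $W\cdot\HH(X)\ne0$.
\end{lem}

\begin{proof}
Let $\nu$ be the infimum of the phases, and choose $0\ne y\in\HH^s(X)_t$ with $t-s<\nu+2t_--1$. As $X$ is acyclic, there is a least $p\ge1$ such that $y$ vanishes in $H^s(F_pX)$. By \eqref{Filtration}, the image of $y$ in $H^s(F_{p-1}X)$ is the boundary of a nonzero class of weight $t$ in $T_p\otimes\HH^{s-1}(X)$. Hence $t-s+1\ge pt_-+\nu$. This forces $p=1$, so $y\in W\cdot\HH(X)$.
\end{proof}

\begin{prop}\label{Acyclic}
An acyclic torsion complex $N$ whose phases are nonnegative is zero in $\mathcal K$.
\end{prop}

\begin{proof}
Suppose that $N\neq0$. For $\alpha\in\mathbb R$, let $\cU_\alpha\subset\mathcal K$ be the closure under direct sums and extensions of the objects $L\otimes N[j]$, where $L$ is a line of weight at least $\alpha-j$. Its objects are acyclic and torsion, with phases at least $\alpha$. Put
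\[
\cV_\alpha=\{Y:\Hom(\cU_\alpha,Y)=0\}.
\]
The shift $[1]$ adds $1$ to the index of $\cU_\alpha$ and of $\cV_\alpha$, and tensoring with a line adds the weight of the line. In a compactly generated triangulated category, the closure under sums and extensions of a set of objects stable under $[1]$ is the aisle of a $t$-structure \cite{Ne}. So every $Y$ lies in a triangle
\[
Y_{\ge\alpha}\to Y\to Y_{<\alpha},\qquad Y_{\ge\alpha}\in\cU_\alpha,\quad Y_{<\alpha}\in\cV_\alpha .
\]

Fix $\epsilon>0$ with $2\epsilon\le3t_+-2$ and $\epsilon\le2t_--1$. Call an object \emph{thin} if it is nonzero and lies in $\cU_\alpha\cap\cV_{\alpha+\epsilon}$ for some $\alpha$. If $Y\in\cU_\alpha\setminus\cU_{\alpha+\epsilon}$, then $Y_{<\alpha+\epsilon}$ is thin, being an extension of $Y$ and $Y_{\ge\alpha+\epsilon}[1]$. Dually, if $Y\in\cV_{\beta+\epsilon}\setminus\cV_\beta$, then $Y_{\ge\beta}$ is thin. Every nonzero object of $\cU_0$ lies in some $\cU_\alpha\setminus\cU_{\alpha+\epsilon}$, so thin objects exist.

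Say that $v$ \emph{kills} $X$ if $\xi_v\colon\Sigma_vX\to X$ is zero. We will construct a thin object killed by all of $\cB$, in contradiction with Lemma~\ref{Koszul}. We use the following observation.

\begin{itemize}
\item[$(*)$] Let $X\to Y\to X'$ be a triangle. If the composite $\Sigma_vX\to X\to Y$ is zero and $\Sigma_vX'\in\cU_{\alpha+\epsilon}$, then $v$ kills $Q=Y_{<\alpha+\epsilon}$.
\end{itemize}
Indeed, let $D$ be the cone of $f\colon X\to Q$. It is an extension of $X'$ and $Y_{\ge\alpha+\epsilon}[1]$, so $\Sigma_vD\in\cU_{\alpha+\epsilon}$. By naturality $\xi_v\circ\Sigma_vf=f\circ\xi_v=0$. Thus $\xi_v\colon\Sigma_vQ\to Q$ factors through $\Sigma_vD$, and is therefore zero.

We now go through the elements of $\cB$, those of $\cB_+$ first. Let $X$ be a thin object killed by the set $S$ of elements treated so far, and let $h$ be the next element. After a shift of weights, $X\in\cU_0\cap\cV_\epsilon$. We must find a thin object killed by $S\cup\{h\}$.

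\medskip
\emph{Case 1: $h\in\cB_+$.} All the elements of $S\cup\{h\}$ have weight $t=t_+$. Put $Y=L_h\otimes X$ and $X'=\langle h\rangle\otimes X$. Since $X$ is nonzero and torsion, $\xi_h$ is not an isomorphism, so $Y\neq0$. Also $Y\in\cU_0\cap\cV_{t+\epsilon}$. Hence there are multiples $\alpha\le\beta$ of $\epsilon$ with
\[
Y\in\cU_\alpha\setminus\cU_{\alpha+\epsilon},\qquad Y\in\cV_{\beta+\epsilon}\setminus\cV_\beta .
\]
For $v\in S\cup\{h\}$ the composite $\Sigma_vX\to X\to Y$ is zero, and $\Sigma_vX'\in\cU_{2t-1}$. If $\alpha+\epsilon\le2t-1$, we are done by $(*)$.

Otherwise $\beta>2t-1-\epsilon\ge1-t+\epsilon$, and we argue dually. Apply the inverse of $\langle h\rangle\otimes-$ to the composite $Y_{\ge\beta}\to Y\to X'$. This gives a map $f\colon K\to X$, with $K\in\cU_{\beta-t}$ thin. We have $f\circ\xi_v=\xi_v\circ\Sigma_vf=0$ for every $v\in S\cup\{h\}$; for $v=h$ this is because consecutive maps in the triangle \eqref{Triangle} compose to zero. So $\xi_v\colon\Sigma_vK\to K$ factors through the fiber of $f$.

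The fiber of $Y_{\ge\beta}\to X'$ is an extension of $Y_{<\beta}[-1]\in\cV_{\beta-1}$ and $X\in\cV_\epsilon$. Hence the fiber of $f$ lies in $\cV_{\max(\beta-1,\epsilon)-t}\subseteq\cV_{\beta-1}$. As $\Sigma_vK\in\cU_{\beta-1}$, we conclude that $v$ kills $K$.

\medskip
\emph{Case 2: $h\in\cB_-$.} By \eqref{Fermion} we have $\Delta(h^j)=\sum_i\binom jih^i\otimes h^{j-i}$, so $L=\kappa[h]$ is a subcomodule of $T$. Because $\kappa$ has characteristic $0$, differentiation is an isomorphism $L/\kappa\cong\langle h\rangle\otimes L$. With $Y=L\otimes X$ we get a triangle
\[
X\to Y\to X',\qquad X'=\langle h\rangle\otimes Y .
\]
In particular $Y\ne0$. The complex $Y$ is an increasing union, hence a homotopy colimit, of iterated extensions of the objects $\langle h\rangle^{\otimes j}\otimes X$. So $Y\in\cU_0$, and we can choose $\alpha$ with $Y\in\cU_\alpha\setminus\cU_{\alpha+\epsilon}$. The map $X\to Y$ factors through $L_h\otimes X$, so its composite with $\xi_v$ is zero for every $v\in S\cup\{h\}$. Finally
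\[
\Sigma_vX'\in\cU_{\alpha+t_-+t_v-1}\subseteq\cU_{\alpha+\epsilon},
\]
and we are done by $(*)$.
\end{proof}

\subsection{Passing to a Limit}

\begin{proof}[Proof of Theorem~\ref{Vanishing}]
We may assume that $\epsilon<1/3$. As in \cite{LL1}, we first take cones by powers of all the generators.

For $v\in\cB$, the complex $X/v^e$ satisfies the hypotheses, and the theorem for $X/v^e$ implies the theorem for $X$. Indeed, given a homogeneous $0\ne y\in\HH(X)$, take $j\ge1$ with $v^{e(j-1)}y\ne0=v^{ej}y$. By \eqref{ConeSequence} we get a nonzero class in $\HH(X/v^e)$ whose degree exceeds that of $y$ by $ej-1$, and whose weight exceeds that of $y$ by the weight of $v^{ej}$. Both slopes in the theorem are below $1$, so the bound for this class gives the bound for $y$, with $C+1$ in place of $C$.

Taking these cones for all $v\in\cB$ in turn, we may assume by \eqref{ConeSequence} that $v^E$ annihilates $\HH(X)$ for every $v\in\cB$, where $E=2^{|\cB|}e$. A word of length $E|\cB|$ contains some letter $E$ times, and by \eqref{Relation} these occurrences can be moved to the right. So all the words of length $E|\cB|$ annihilate $\HH(X)$.

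Let $\lambda$ be the limit superior of $s/(\frac23a+\frac12m)$ as $a+m\to\infty$ along the support of $\HH(X)$. (If the support is finite there is nothing to prove.) By admissibility $\lambda\le2$, and we must show that $\lambda\le1$. Suppose that $\lambda>1$, and pass to real weights with $t_+=2\lambda/3$ and $t_-=\lambda/2$. Let $\Omega$ be the set of $(s,t)$ with $\HH^s(X)_t\ne0$. It has finitely many points with $t$ below any given bound, and $\liminf(t-s)/t=0$ as $t\to\infty$ in $\Omega$.

We choose points of $\Omega$ at which the phase is nearly minimal, as in Ekeland's variational principle. Let $j\ge2$ and $\rho=1/(10j)$. There is a constant $C_j$ with $t-s\ge-\rho t-C_j$ on $\Omega$. Choose $(s',t')\in\Omega$ with $t'-s'\le\rho t'$ and $t'\ge\max(j,C_j/\rho)$. On $\Omega$ we then have
\[
t-s+|t-t'|/j\ \ge\ -2\rho t'+9\rho|t-t'| .
\]
So the left side attains its minimum, which is at most $\rho t'$, at a point $(s_j,t_j)$ with $|t_j-t'|\le t'/3$. In particular $s_j\ge t_j-\rho t'\ge j/2$. Let $X_j$ be the shift of $X$ that moves $(s_j,t_j)$ to $(0,0)$. By minimality and the triangle inequality,
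\begin{equation}\label{Ekeland}
\HH^0(X_j)_0\ne0,\qquad\text{and}\qquad\HH^s(X_j)_t=0\quad\text{if}\quad t-s<-|t|/j .
\end{equation}

Taking products in each degree and weight separately, put
\[
N=\bigcup_{p\ge0}\Big(\prod_jF_pX_j\Big/\bigoplus_jF_pX_j\Big).
\]
As $T_{\le p}$ is finite-dimensional, $N$ is a complex of cofree comodules, the $p$th term of the union is $F_pN$, and $\HH(N)=\prod_j\HH(X_j)/\bigoplus_j\HH(X_j)$. Thus $N$ is torsion. By \eqref{Ekeland} it is nonzero, and its phases are nonnegative.

We claim that $N$ is acyclic. Fix $(s,t)$. By \eqref{Ekeland} there is a $p_0$, independent of $j$, such that $T_p\otimes\HH(X_j)$ vanishes in weight $t$ and degrees $s-1,s$ for all $p>p_0$. By \eqref{Filtration} we get $H^s(F_pX_j)_t=H^s(X_j)_t$ for $p\ge p_0$. This is zero for large $j$, since $X$ is admissible and $s_j\to\infty$. So $H^s(F_pN)_t=0$ for $p\ge p_0$, and the claim follows. We have contradicted Proposition~\ref{Acyclic}.
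\end{proof}

\section{Homology of Hurwitz Spaces}\label{s:hurwitz}

\subsection{Marked Branch Points}

Take $\kappa=\Q$ and $\Gamma=G\times\{\pm1\}^2$. Let $\cB_+=\{x_g\}_{g\in R}$ and $\cB_-=\{y_g\}_{g\in R}$, with
\[
|x_g|=(g,-1,-1),\quad|y_g|=(g,-1,1),\quad(\gamma,\alpha,\beta)\cdot x_g=\alpha x_{\gamma g\gamma^{-1}},\quad(\gamma,\alpha,\beta)\cdot y_g=\beta y_{\gamma g\gamma^{-1}} .
\]
Then \eqref{Fermion} holds. Let $V$ be the space $W$ with the braiding $v\otimes w\mapsto-(|v|\cdot w)\otimes v$. This is the Hurwitz move, with a sign when two letters $y$ cross. Up to inverting the braiding, $V$ is the space $\kappa R_\wedge$ of \cite{ES}. We use weights $(\ba,\bmm)\in\Z^k\times\Z^k$, where $a_j$ and $m_j$ count the letters $x_g$ and $y_g$ with $g\in R_j$, and we put $a=\sum_ja_j$.

Let $A=\bigoplus_sT_{>0}^{\otimes s}$ be the cobar construction of $T$. By \cite[Theorem 1.3]{ETW}, its part with $n$ letters is the Fox--Neuwirth--Fuks complex, whose cohomology in degree $s$ is $H_{n-s}(B_n,V^{\otimes n})$, and the product in $A$ induces juxtaposition of braids. For a differential graded left $A$-module $U$, the twisted tensor product $T\otimes U$ is a complex in the sense of Section~\ref{s:vanishing}. Its socle is $U$, and $W$ acts on $\HH(T\otimes U)$ by left multiplication, up to sign.

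Let $U\subset A$ be the ideal spanned by the words whose labels generate $G$, and put $X=T\otimes U$. In weight $(\ba,\bmm)$ we write $\HH_i=\HH^{a+m-i}$. A word is a tuple of elements of $R$ together with a set of marked positions, so
\begin{equation}\label{Identification}
\HH_i(X)_{\ba,\bmm}=H_i(\CHur^{\ba+\bmm},\Lambda^{\bmm}).
\end{equation}
Multiplication by $x_g$ adds an unmarked branch point with label $g$, and preserves $i$.

\begin{lem}\label{Admissible}
The complex $X$ is admissible.
\end{lem}

\begin{proof}
Only the vanishing of $H^s(X)$ for large $s$ needs proof. For a subgroup $H\le G$, let $T_H\subseteq T$ be spanned by the words with all labels in $H$. Hurwitz moves preserve the subgroup generated by the labels, so the projection $\pi\colon T\to T_H$ is a map of coalgebras. The cobar construction $A_H$ of $T_H$ is thus a quotient of $A$, and $T\otimes A_H$ is the cobar complex of $T$ as a right $T_H$-comodule.

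For $w\in T$ and $b\in T_H$, the coaction on $wb$ is $\sum w'(|w''|\cdot b')\otimes\pi(w'')b''$. If $\pi(w'')\ne0$, then $|w''|$ preserves $T_H$. So the subspaces $T_{\le j}\cdot T_H$ are subcomodules. The successive quotients are the cofree comodules $\bigoplus_ww\otimes T_H$, where $w$ runs over the words of length $j$ that do not end with a label from $H$. Hence $H^s(T\otimes A_H)=0$ for $s>0$.

Let $U_H\subseteq A_H$ be spanned by the words whose labels generate $H$. The module $A_H/U_H$ is an iterated extension of the modules $U_{H'}$ with $H'<H$. By induction on $|H|$ we get $H^s(T\otimes U_H)=0$ for $s>\log_2|H|$. Now take $H=G$.
\end{proof}

\subsection{The Stable Value}

Let $\mathsf c$ be a finite rack with connected components $\mathsf c_1,\dots,\mathsf c_r$. Let $\CHur^{\mathsf c}_{\nu_1,\dots,\nu_r}$ be the Hurwitz space of the tuples that generate $\mathsf c$ and have $\nu_j$ entries in $\mathsf c_j$. Let $\mathsf c/\mathsf c_1$ be the rack of orbits in $\mathsf c$ under the action of $\mathsf c_1$.

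\begin{thm}[{\cite[Theorem 1.4.1]{LL1}, \cite[Theorem 1.4.6]{LL2}}]\label{LL}
Suppose that $\nu_1$ is large enough in terms of $\mathsf c$ and $i$. Then appending any element of $\mathsf c_1$ induces an isomorphism
\[
H_i(\CHur^{\mathsf c}_{\nu_1,\dots,\nu_r},\Q)\to H_i(\CHur^{\mathsf c}_{\nu_1+1,\nu_2,\dots,\nu_r},\Q).
\]
Moreover, the map from any component of $\CHur^{\mathsf c}_{\nu_1,\dots,\nu_r}$ to the component of $\CHur^{\mathsf c/\mathsf c_1}_{\nu_1,\dots,\nu_r}$ below it induces an isomorphism on $H_i(-,\Q)$.
\end{thm}

The next lemma follows the deduction of representation stability in \cite{LL2}.

\begin{lem}\label{StableValue}
Fix $i$ and $\bmm$.
\begin{enumerate}
\item If $g\in R_j$ and $a_j$ is large enough, then $x_g$ maps $\HH_i(X)_{\ba,\bmm}$ isomorphically onto the group with $a_j+1$ in place of $a_j$.
\item If all the $n_j$ are large enough, then $H_i(Z,\Lambda^{\bmm})\cong H_i(\Conf^{\bn}(\C),\Lambda^{\bmm})$ for every component $Z$ of $\CHur^{\bn}$.
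\end{enumerate}
\end{lem}

\begin{proof}
Let $\bn=\ba+\bmm$. We may assume that the classes $R_j$ with $n_j>0$ generate $G$, as otherwise the spaces are empty. Let $\widetilde{\mathrm H}\to\CHur^{\bn}$ be the cover that selects, for each $j$, an ordered set of $m_j$ branch points of color $j$. The group \eqref{Identification} is the sign-isotypic part of $H_i(\widetilde{\mathrm H},\Q)$ for $\prod_jS_{m_j}$.

Let $\mathsf c$ consist of one copy of $R_j$ for each $j$ with $a_j>0$, and of $m_j$ further copies of $R_j$ for each $j$. It is a rack in which every element acts on every copy by conjugation, and the copies are its connected components. A tuple meeting every copy generates $\mathsf c$ if and only if its labels generate $G$. Hence $\widetilde{\mathrm H}=\CHur^{\mathsf c}_{\ba,1,\dots,1}$. Prepending and appending $g$ differ by the automorphism that conjugates all the labels by $g$, so (1) follows from Theorem~\ref{LL}.

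For (2), apply the second part of Theorem~\ref{LL} $k$ times, dividing in turn by the unmarked copies of $R_1,\dots,R_k$. As $R$ generates $G$, the last quotient is the trivial rack on the set of copies. So each component of $\widetilde{\mathrm H}$ maps to $\Conf^{\ba,1,\dots,1}(\C)$ by an isomorphism on $H_i(-,\Q)$. To finish by taking isotypic parts, we need the preimage of $Z$ in $\widetilde{\mathrm H}$ to be connected. It suffices that $\pi_1(Z)\to\prod_jS_{n_j}$ be surjective. This is proved in \cite{Sh}; we recall a short argument that uses a device of Conway--Parker and Fried--V\"olklein \cite{FV}.

If $n_j>e|R_j|$, then by the pigeonhole principle the orbit $Z$ contains a tuple $(g,\dots,g,w)$ that starts with $e$ copies of some $g\in R_j$, and in which $w$ generates $G$. The pure braid carrying the initial block around the first $l$ entries of $w$ conjugates the block by the product of these entries. It fixes $w$, since $g^e=1$. So pure braids can replace $g$ by any element of $R_j$. Two equal entries of a tuple are transposed by a braid that fixes the tuple: make them adjacent, exchange them, and go back. So the image of $\pi_1(Z)$ contains the transposition of the first position with any other position of color $j$.
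\end{proof}

\subsection{The Stable Range}

Choose $g_j\in R_j$ and put $z_j=x_{g_j}^e$. Let $Y$ be obtained from $X$ by taking the cones of $z_1,\dots,z_k$, in any order. Let $\beta_i(a,m)$ be the sum of the dimensions of $\HH_i(Y)_{\ba,\bmm}$ over all weights with totals $a$ and $m$.

\begin{prop}\label{Betti}
For every $\epsilon>0$ there is a constant $C$ such that
\begin{equation}\label{BettiSupport}
\beta_i(a,m)=0\qquad\text{if}\quad i<\Big(\frac13-\epsilon\Big)a+\Big(\frac12-\epsilon\Big)m-C .
\end{equation}
Moreover, for all $i,a,m$, and $\bn$ we have
\begin{equation}\label{BettiSize}
\beta_i(a,m)\ll\binom{a+m}{m}\Big(\frac{3|R|}2\Big)^{a+m}2^i,\qquad
\sum_{m_1+\dots+m_k=m}\dim H_i(\CHur^{\bn},\Lambda^{\bmm})\le\sum_{a\ge0}\beta_i(a,m).
\end{equation}
\end{prop}

\begin{proof}
The complex $Y$ is admissible by Lemma~\ref{Admissible}. By \eqref{Fermion} and \eqref{Relation}, each $y_g^2$ acts as zero. By Lemma~\ref{StableValue}(1), \eqref{ConeSequence}, and the five lemma, $\HH_i(Y)_{\ba,\bmm}$ vanishes once some $a_j$ is large in terms of $i$ and $\bmm$. So each $x_g$ acts locally nilpotently, and Theorem~\ref{Vanishing} with $s=a+m-i$ gives \eqref{BettiSupport}.

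The part of $A$ with $n\ge1$ letters, $m$ of them marked, has dimension $\binom nm|R|^n\binom{n-1}i$ in degree $n-i$. Since $\binom{n-1}i\le(3/2)^n2^i$, the first bound in \eqref{BettiSize} follows from \eqref{ConeSequence}.

Let $X'$ be $X$ or one of the intermediate cones, and let $\mathbf e_j$ be the $j$th standard basis vector. Induction on $a_j$ using \eqref{ConeSequence} gives
\begin{equation}\label{Nakayama}
\dim\HH_i(X')_{\ba,\bmm}\le\sum_{l\ge0}\dim\HH_i(X'/z_j)_{\ba-le\mathbf e_j,\bmm}.
\end{equation}
Applying this $k$ times, we get the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Stability}]
We may assume that $\epsilon<1/3$. The vanishing statement is immediate from Proposition~\ref{Betti}. The map in the theorem is surjective by transfer, so we only need to compare dimensions. If $n_{\min}$ is bounded, then for large $C$ the claimed range lies within the vanishing range. So we may assume that $n_{\min}$ is large.

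Fix $j$, and form $Y$ by taking the cone of $z_j$ first. By \eqref{BettiSupport}, and \eqref{Nakayama} for the other indices, $\HH_i(X/z_j)_{\ba,\bmm}$ vanishes for $i<(\frac13-\epsilon)a_j+(\frac12-\epsilon)m-C$. As $a_j\ge n_j-m$, it follows from \eqref{ConeSequence} that
\[
z_j\colon H_i(\CHur^{\bn},\Lambda^{\bmm})\to H_i(\CHur^{\bn+e\mathbf e_j},\Lambda^{\bmm})
\]
is an isomorphism for $i<(\frac13-\epsilon)n_j+\frac m6-C-1$. The case $i=m=0$ shows that $z_j$ is bijective on components. So it is an isomorphism on each component separately.

The same conclusion holds for $\Conf^{\bn}(\C)$, which is the case of $(\Z/2\Z)^k$ with its standard generators. In the claimed range we can therefore make all the $n_j$ arbitrarily large without changing either dimension, and conclude by Lemma~\ref{StableValue}(2).
\end{proof}

\section{Primality of Conductors}\label{s:primes}

For a monic squarefree $f\in\F_q[t]$ define $\mu_m(f)$ by
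\[
\sum_m\mu_m(f)y^m=\prod_{P\mid f}(1-y^{\deg P}),\qquad\text{so that}\qquad\mu_m(f)=\sum_{d\mid f,\ \deg d=m}\mu(d).
\]
The product is $\det(1-y\sigma_f)$, where $\sigma_f$ is the Frobenius permutation of the roots of $f$. Hence $(-1)^m\mu_m$ is the trace function of $\wedge^m\Perm_n$. If $\deg f=n\ge1$, differentiation at $y=1$ gives
\begin{equation}\label{Detect}
\mathbf 1_{\mathrm{irr}}(f)=-\frac1n\sum_mm\,\mu_m(f).
\end{equation}
We will estimate the differences
\[
D_{\bmm}=\sum_{L\in\cE_q^R(G;\bn)}\prod_j\mu_{m_j}(f_{L,j})-c(\bn)\sum_{(f_1,\dots,f_k)\in\Conf^{\bn}(\F_q)}\prod_j\mu_{m_j}(f_j).
\]

The scheme $\mathsf{Hur}^{\bn}_{G,R}$ is finite \'etale over $\Conf^{\bn}$ over a base of mixed characteristic, and its complex points form the union of those components of $\CHur^{\bn}$ whose tuples have product $1$ \cite[Section 3.2]{ES}. Its $\F_q$-points lie on the $c(\bn)$ geometric components defined over $\F_q$. Let $\pi\colon\mathsf Z\to\Conf^{\bn}$ be one of them, and let $Z$ be the corresponding complex component. Comparison of cohomology and Poincar\'e duality (\cite[Proposition 7.7]{EVW}, \cite[Theorem 4.1.1]{ES}) give
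\[
\dim H_c^{2n-i}(\mathsf Z_{\overline{\F}_q},\Lambda^{\bmm}\otimes\Q_\ell)=\dim H_i(Z,\Lambda^{\bmm}),
\]
and likewise for $\Conf^{\bn}$. Write $\pi_*\Q_\ell=\Q_\ell\oplus\mathcal F$. The sheaf $\mathcal F\otimes\Lambda^{\bmm}$ is pure of weight $0$, and its $H_c^{2n-i}$ vanishes in the range of Theorem~\ref{Stability}. The Grothendieck--Lefschetz trace formula and Deligne's bound \cite{De} now give
\begin{equation}\label{TraceBound}
|D_{\bmm}|\le\sum_{i\ge(\frac13-\epsilon)n_{\min}+\frac m6-C}q^{n-i/2}\dim H_i(\CHur^{\bn},\Lambda^{\bmm}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Main}]
We claim that
\begin{equation}\label{TotalBound}
\sum_{\bmm}(1+m)^k|D_{\bmm}|\ll q^n\eta^{n_{\min}} .
\end{equation}
If $|R|=1$ then $\mathcal F=0$, and there is nothing to prove. Otherwise $q>6^6$, so $z=2q^{-1/2}$ satisfies $z^{1/6}<1/2$, and $(1+m)^kz^{m/6}\ll2^{-m}$. We insert Proposition~\ref{Betti} into \eqref{TraceBound}, and put $l=a+m$. Only degrees $i\ge(\frac13-\epsilon)\max(l,n_{\min})+\frac m6-C$ contribute, so the left side of \eqref{TotalBound} is
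\[
\ll q^n\sum_{l\ge0}\sum_{m=0}^l\binom lm2^{-m}\Big(\frac{3|R|}2\Big)^lz^{(\frac13-\epsilon)\max(l,n_{\min})}
=q^n\sum_{l\ge0}\Big(\frac{9|R|}4\Big)^lz^{(\frac13-\epsilon)\max(l,n_{\min})}.
\]
Since $\frac94\cdot2^{1/3}<3$, we can choose $\epsilon$ with $\frac94|R|z^{1/3-\epsilon}\le\eta<1$. The terms then decrease geometrically on both sides of $l=n_{\min}$, and \eqref{TotalBound} follows.

The term $\bmm=0$ gives the count of $\cE_q^R(G;\bn)$. By \eqref{Detect} and \eqref{TotalBound}, $\#\cP_q^R(G;\bn)$ equals $c(\bn)$ times the number of tuples of distinct monic irreducibles of degrees $n_1,\dots,n_k$, up to $O(q^n\eta^{n_{\min}}/(n_1\cdots n_k))$. By the prime polynomial theorem, that number of tuples is
\[
\frac{q^n}{n_1\cdots n_k}\big(1+O(q^{-n_{\min}/2})\big).
\]
Also $c(\bn)$ is bounded, by Proposition~\ref{Betti} with $i=m=0$. This gives the count of $\cP_q^R(G;\bn)$. Finally \eqref{OneClass} follows, as $\#\Conf^n(\F_q)=q^n-q^{n-1}$ for $n\ge2$.
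\end{proof}

\begin{proof}[Proof of Theorem~\ref{Mobius}]
The trace function of $\Lambda^{\bn}$ is $(-1)^n\mu$. By Theorem~\ref{Stability}, $H_i(\CHur^{\bn},\Lambda^{\bn})$ vanishes for $i<(\frac12-\epsilon)n-C$. Its dimension is always at most $\binom{n-1}i|R|^n$. The trace formula and Deligne's bound give the result.
\end{proof}

\section{Cubic Fields of Prime Discriminant}\label{s:cubic}

In this section $q$ is coprime to $6$, $R$ is the class of transpositions in $S_3$, $n=2N$ is large, and $\cE=\cE_q^R(S_3;n)$. Theorem~\ref{Stability} will handle the large divisors in \eqref{Detect}. For the small ones we need the following count. Put
\[
\lambda(w)=(1-w^3)(1+w^3-w^5-w^6),\qquad\lambda_1(w)=(1-w^3)(w^3+w^4-w^5-w^6),\qquad B(u)=-\frac{(1+u)^2}{3u(1-u)}.
\]

\subsection{Small Divisors}

\begin{prop}\label{TypeOne}
There is an absolute constant $\theta>0$ such that, uniformly for monic squarefree $d$ with $\deg d\le\theta N/2$, the number of $L\in\cE$ with $d\mid f_L$ is
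\[
\Big(1-\frac1q\Big)q^{2N}\prod_{P\mid d}\frac1{|P|+1}
+\sum_{u^3=1/q}B(u)(q^2u)^N\prod_{P\mid d}\lambda_1(u^{\deg P})\prod_{P\nmid d}\lambda(u^{\deg P})+O\big(q^{(5/3-\theta+o(1))N}\big).
\]
\end{prop}

Counts of this kind, with finitely many local conditions and a better error term, are in \cite{Ah}. We need squarefree discriminants and the Euler product in the secondary term, so we give a proof. It follows the slicing and the discriminant-reducing sieve of \cite{BST}, which are used over function fields in \cite{Zh,Ku,Ah}. Throughout, $\theta$ is a small absolute constant, and we use that a nonzero polynomial of degree $O(N)$ has $q^{o(N)}$ monic divisors.

\subsection{A Sieve for Cubic Forms}

The groupoid of cubic algebras over $\mathbb P^1$ is equivalent to that of pairs $(\mathcal W,f)$, where $\mathcal W$ is a vector bundle of rank $2$ and $f$ is a section of $\Sym^3\mathcal W\otimes(\det\mathcal W)^{-1}$. The equivalence respects base change and discriminants \cite[Theorem 2.1]{Wo}. Write $\mathcal W=\cO(a)\oplus\cO(b)$ with $a\le b$, and for the rest of the paper put
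\[
N'=a+b,\qquad l=b-a,\qquad e=2a-b .
\]
Then $f=f_0x^3+f_1x^2y+f_2xy^2+f_3y^3$, where $f_i\in H^0(\cO(e+il))$ is a polynomial of degree at most $e+il$. The discriminant $\Delta$ of $f$ is a section of $\cO(2N')$. We have $|\Aut\mathcal W|=(q-1)^2q^{l+1}$, with an extra factor $q+1$ if $l=0$.

We give each form the \emph{mass} $1/|\Aut\mathcal W|$. A form that is irreducible over $\F_q(t)$ has $f_0\ne0$, so we only consider bundles with $e\ge0$. On such a bundle the total mass of all forms is $O(q^{2N'-l})$. Let $\cN(N';\Phi)$ be the total mass of the irreducible forms on bundles of degree $N'$, counted with a weight $\Phi$. We will use the following local weights.
\begin{itemize}
\item $\rho_P$ is the indicator of $P\mid\Delta$.
\item $\tau_P$ is the indicator of $f\bmod P$ being a scalar multiple, possibly zero, of a cube.
\item $\omega_P$ is the number of simple rational roots of $f\bmod P$.
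\item $\sigma_\infty$ is the indicator of $f$ having three distinct rational roots at $\infty$.
\end{itemize}
For squarefree $r$ we put $\tau_r=\prod_{P\mid r}\tau_P$ and $\omega_r=\prod_{P\mid r}\omega_P$.

An irreducible form with $N'=N$, $\sigma_\infty=1$, and $\Delta$ squarefree defines the maximal order of a simply ramified cubic field. This field has no automorphisms, and it gives rise to $6$ elements of $\cE$, whose conductor is $\Delta$ up to a scalar. All of $\cE$ arises in this way.

The indicator of $P^2\mid\Delta$ is $\tau_P+s_P$, where $s_P$ is the indicator of $P^2\mid\Delta$ with $f\bmod P$ having a simple root. When $s_P=1$, the completed algebra is $\cO_P\times\cO_P[\sqrt D]$ with $P^2\mid D$, and we replace it by $\cO_P\times\cO_P[\sqrt D/P]$. This identifies the algebras having $s_P=1$ with the algebras equipped with a direct factor $\cO_P$ at $P$, that is, with a simple root modulo $P$. It lowers $N'$ by $\deg P$ and changes nothing away from $P$. Inclusion--exclusion therefore gives
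\begin{equation}\label{Sieve}
\#\{L\in\cE:d\mid f_L\}=6\sum_{r_1,r_2}\mu(r_1r_2)\,\cN(N-\deg r_1;\Phi),\qquad
\Phi=\sigma_\infty\,\omega_{r_1}\tau_{r_2}\prod_{P\mid d,\ P\nmid r_1r_2}\rho_P,
\end{equation}
where $r_1,r_2$ are monic, squarefree, and coprime. From now on $N'=N-\deg r_1$. Note that $0\le\Phi\le q^{o(N)}\tau_{r_2}$. Put $N_0=(\frac13+\theta)N$.

\begin{lem}\label{Tail}
The terms of \eqref{Sieve} with $\deg r_1r_2>N_0$ contribute $O(q^{(5/3-\theta+o(1))N})$.
\end{lem}

\begin{proof}
It suffices to show that
\begin{equation}\label{TailBound}
\sum_{\deg r>y}\cN(N';\tau_r)\ll q^{o(N)}\big(q^{2N'-\max(y,0)}+q^{3N'/2}\big).
\end{equation}
Indeed, taking $y=N_0-\deg r_1$ and summing over $r_1$, we then get $q^{o(N)}(q^{2N-N_0}+q^{3N/2})$.

Each irreducible form is counted for $q^{o(N)}$ values of $r$, since $r\mid\Delta\ne0$. This settles the case $y\le0$. The forms with $f_1^2=3f_0f_2$ are determined by $f_0,f_1,f_3$, and $b\ge N'/2$, so their total mass is $O(q^{3N'/2})$.

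For the other forms write $r=r'r''$, where $r'=\gcd(r,f_0)$ has degree $j\le e$. If $\tau_r(f)=1$, then $r'$ divides $f_0,f_1,f_2$. For a given $r'$ this happens for a proportion $q^{-3j}$ of the triples. Given the triple, there are $q^{o(N)}$ choices of $r''$, as $r''\mid f_1^2-3f_0f_2$. Then $f_3$ is determined modulo $r''$, which leaves a proportion at most $q^{j-y}+q^{-N'/2}$ of its values. Summing over the at most $q^j$ choices of $r'$, over $j$, and over the bundles, we get \eqref{TailBound}.
\end{proof}

Let $\mathfrak m$ be the reduced divisor supported at $\infty$ and at the primes dividing $dr_1r_2$, so that $\Phi(f)$ depends only on $f\bmod\mathfrak m$. Let $\overline\Phi(f_0)$ be the mean of $\Phi$ over all residues of $(f_1,f_2,f_3)$ modulo $\mathfrak m$. Let $\mathcal M(N';\Phi)$ be the total mass of all forms with $f_0\ne0$, counted with weight $\overline\Phi(f_0)$.

\begin{lem}\label{Slicing}
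Replacing $\cN$ by $\mathcal M$ in the terms of \eqref{Sieve} with $\deg r_1r_2\le N_0$ changes their sum by $O(q^{(3/2+o(1))N})$.
\end{lem}

\begin{proof}
We first add the reducible forms with $f_0\ne0$. By Gauss's lemma, such a form is the product of a linear form with coefficients of degrees at most $j,j+l$ and a quadratic form with coefficients of degrees at most $e-j,e-j+l,e-j+2l$, for some $0\le j\le e$. On one bundle their mass is thus $O(q^{3e+3l})=O(q^{3a})$, and on all bundles it is $O(q^{3N'/2})$.

If $\tau_{r_2}(f)=1$, then $r_2$ divides both $f_1^2-3f_0f_2$ and $f_1f_2-9f_0f_3$. Unless both vanish, there are $q^{o(N)}$ choices of $r_2$. If both vanish, then $f$ is determined by $f_0,f_1$, and such forms have total mass $O(q^{N'})$. So the reducible forms contribute at most
\[
q^{o(N)}\sum_{\deg r_1\le N_0}\big(q^{3N'/2}+q^{N'+N_0}\big)\ll q^{(3/2+o(1))N}.
\]

Now fix a bundle and $f_0\ne0$, and trivialize $\cO(1)$ along $\mathfrak m$. Expand $\Phi$ in characters $\chi=(\chi_1,\chi_2,\chi_3)$ of $(f_1,f_2,f_3)\bmod\mathfrak m$. The mean of $\Phi$ over the global sections $(f_1,f_2,f_3)$ is the sum of the coefficients $\widehat\Phi(\chi)$ over those $\chi$ that are trivial on global sections. The trivial character gives $\overline\Phi(f_0)$. Since $H^0(\cO(j))$ surjects onto the residues modulo any divisor of degree at most $j$, a nontrivial $\chi_1$ has conductor of degree greater than $a$, and a nontrivial $\chi_2$ or $\chi_3$ has conductor of degree greater than $b$.

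Suppose that $\deg\mathfrak m\le b$, so that $\chi_2$ and $\chi_3$ are trivial. At a place where $f_0$ does not vanish, the substitutions $x\mapsto x+cy$ preserve $f_0$ and the local weight, and move $f_1$ through all residues. Hence $\widehat\Phi(\chi)=0$ unless the conductor of $\chi_1$ is contained in the divisor of $f_0$. That divisor has degree $e\le a$. So in this case there is no error.

Suppose that $\deg\mathfrak m>b$. Then
\[
\frac N3-\frac{\theta N}2\le\frac{N'}2\le b<\deg\mathfrak m\le\frac N3+2\theta N,
\]
so $a$, $b$, $\deg r_1$, and $\deg\mathfrak m$ are all $N/3+O(\theta N)$, with absolute implied constants. There are $q^{O(\theta N)}$ characters $\chi$ to consider. Each nontrivial one is nontrivial at a set of primes $P\mid r_1$ of total degree $N/3-O(\theta N)$.

At such a prime the local Fourier coefficient has absolute value at most $3/|P|$. Indeed, modulo $P$ we have
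\[
\omega_P=\sum_{z}\mathbf 1_{f(z,1)=0}-\sum_z\mathbf 1_{f(z,1)=f_x(z,1)=0}+\mathbf 1_{f_0=0}(1-\mathbf 1_{f_1=0}).
\]
The first sum is over pairwise nonparallel planes, the second is over $|P|$ lines, and so each of the three terms contributes at most $1/|P|$. Thus $|\widehat\Phi(\chi)|\le q^{-N/3+O(\theta N)}$. We multiply this by the total mass $O(q^{2N'})$ and by the number $q^{N/3+O(\theta N)}$ of pairs $r_1,r_2$. The result is $q^{4N/3+O(\theta N)}$, which suffices for small $\theta$.
\end{proof}

\subsection{The Two Main Terms}

\begin{proof}[Proof of Proposition~\ref{TypeOne}]
For a local weight, let $\nu$ be its mean over $(f_1,f_2,f_3)$ when the residue of $f_0$ is nonzero, and let $\nu'$ be its mean when that residue is zero. Put $g(w)=\nu+(\nu'-\nu)w$. Counting polynomials over the residue field, of order $Q$, gives
\begin{gather*}
g_{\omega}(w)=(1-Q^{-1})(1+w),\qquad g_{\tau}(w)=Q^{-2},\qquad g_{\rho}(w)=Q^{-1}\big(1+(1-Q^{-1})w\big),\\
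g_{\sigma}(w)=\frac{q-1}{6q^2}\big(q-2+(2q-1)w\big).
\end{gather*}
Let $g_\Phi(u)$ be the product over the places $P$ in $\mathfrak m$ of the appropriate $g(u^{\deg P})$, and let $\zeta(u)=1/((1-u)(1-qu))$. Sections $f_0\ne0$, up to scalars, are effective divisors of degree $e$ on $\mathbb P^1$. So the sum of $\overline\Phi(f_0)$ over $f_0\neq0$ is $(q-1)c_e$, where $\sum_ec_eu^e=\zeta(u)g_\Phi(u)$. There are $q^{3b+3}$ triples $(f_1,f_2,f_3)$, and $3a=N'+e$. Hence
\[
\mathcal M(N';\Phi)=\frac{q^2}{q-1}\,q^{5N'/3}\sum_{\substack{0\le e\le N'/2\\ e\equiv-N'\ (3)}}c_e\,q^{-e/3},
\]
where a term with $e=N'/2$ is to be divided by $q+1$.

For odd $N'$ put $E=(N'-3)/2$ and $K(u)=\frac1{1-qu^3}$. For even $N'$ put $E=N'/2$ and $K(u)=\frac1{1-qu^3}-\frac q{q+1}$. The last sum is $q^{-E/3}$ times the coefficient of $u^E$ in $\zeta g_\Phi K$. We compute this coefficient by moving the contour to $|u|=q^{-1/6}$, on which $g_\Phi\ll q^{o(N)}|r_2|^{-2}$. We cross simple poles at $u=1/q$ and at the roots of $u^3=1/q$, and for both parities we get
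\[
\mathcal M(N';\Phi)=\frac{q^4g_\Phi(1/q)}{(q-1)^2(q^2-1)}\,q^{2N'}+\frac{q^2}{3(q-1)}\sum_{u^3=1/q}\zeta(u)g_\Phi(u)(q^2u)^{N'}+O\Big(\frac{q^{19N'/12+o(N)}}{|r_2|^2}\Big).
\]

The errors sum over $r_1,r_2$ to $O(q^{(19/12+o(1))N})$. In the two main terms we drop the condition $\deg r_1r_2\le N_0$, at a cost of $q^{o(N)}(q^{2N-N_0}+q^{5N/3-2N_0/3})$. They then become Euler products.

In the first one, with $g$ evaluated at $1/Q$, the factor at $P\nmid d$ is
\[
1-g_\tau-Q^{-2}g_\omega=(1-Q^{-2})^2,
\]
and the factor at $P\mid d$ is $g_\rho-g_\tau-Q^{-2}g_\omega=(1-Q^{-2})^2/(Q+1)$. We also have $\prod_P(1-|P|^{-2})=1-1/q$ and $g_\sigma(1/q)=(q-1)(q^2-1)/(6q^3)$. With the factor $6$ in \eqref{Sieve}, this gives the first term of the proposition.

In the second one $w=u^{\deg P}$ satisfies $w^3=1/Q$ and $(q^2u)^{-\deg P}=w^5$. The factors at $P\nmid d$ and at $P\mid d$ are
\[
1-g_\tau-w^5g_\omega=\lambda(w),\qquad g_\rho-g_\tau-w^5g_\omega=\lambda_1(w).
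\]
Finally, for $u^3=1/q$ we have $g_\sigma(u)=\frac{q-1}{6q}(1-u)(1+u)^3$ and $1-qu=-(1-u^2)/u^2$, so that $\frac{2q^2}{q-1}\zeta(u)g_\sigma(u)=B(u)$. Together with Lemmas~\ref{Tail} and~\ref{Slicing}, this completes the proof.
\end{proof}

\subsection{Prime Discriminants}

\begin{proof}[Proof of Theorem~\ref{Cubic}]
By the classical theorem of Clebsch, the braid group is transitive on the tuples of transpositions that generate $S_3$ and have product $1$. So $c(n)=1$. By \eqref{Detect} and the prime polynomial theorem,
\begin{equation}\label{PrimeSplit}
n\cdot\#\cP_q^R(S_3;n)=q^n-\sum_mmD_m+O(q^{n/2}).
\end{equation}

Put $M=\theta N/2=\theta n/4$. The groups $H_i(\CHur^n,\Lambda^m)$, for all $i$ and $m$ together, have dimension at most $12^n$. So \eqref{TraceBound} with $\epsilon=\theta/48$ gives
\[
\sum_{m>M}m|D_m|\ll n\,12^nq^{(5/6+\epsilon/2)n-M/12}=n\,12^nq^{(5/6-\theta/96)n}.
\]
This is $O(q^{(5/6-\theta/100)n})$ once $q$ exceeds an absolute constant.

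Now let $m\le M$. For squarefree $d$ of degree $m$, the number of $f\in\Conf^n(\F_q)$ divisible by $d$ is the coefficient of $y^{n-m}$ in $\frac{1-qy^2}{1-qy}\prod_{P\mid d}(1+y^{\deg P})^{-1}$. Moving the contour to $|y|=q^{-1/2}$, we see that it equals the first term in Proposition~\ref{TypeOne}, up to $O(q^{n/2+o(n)})$. Hence
\[
D_m=\sum_{u^3=1/q}B(u)(q^2u)^N\,[y^m]\,\Xi_u(y)+O\big(q^{(5/3-\theta/2+o(1))N}\big),
\]
where
\[
\Xi_u(y)=\prod_P\big(\lambda(u^{\deg P})-y^{\deg P}\lambda_1(u^{\deg P})\big).
\]

We compare $\Xi_u$ with $1-y=\prod_P(1-y^{\deg P}/|P|)$. Since $\lambda(w)=1+O(w^5)$ and $\lambda_1(w)=w^3+O(w^4)$, the Euler product of $\Xi_u(y)/(1-y)$ converges absolutely for $|y|<q^{1/3}$. So the coefficients of $\Xi_u$ are $O(q^{-m/4})$, and we may extend the sum over $m\le M$ to all $m$. As $\lambda-\lambda_1=(1-w^3)(1-w^4)$, evaluating that Euler product at $y=1$ gives
\[
-\sum_mm\,[y^m]\,\Xi_u(y)=-\Xi_u'(1)=\prod_P(1-u^{4\deg P})=1-qu^4=1-u .
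\]
Therefore \eqref{PrimeSplit} becomes
\begin{align*}
n\cdot\#\cP_q^R(S_3;n)&=q^n+\sum_{u^3=1/q}B(u)(1-u)(q^2u)^N+O\big(q^{(5/6-\theta/100)n}\big)\\
&=q^n-\frac{q^n}3\sum_{u^3=1/q}\big(u^{N-1}+2u^N+u^{N+1}\big)+O\big(q^{(5/6-\theta/100)n}\big).
\end{align*}
Only the exponent divisible by $3$ survives the sum over $u$. It equals $3\lfloor(n+2)/6\rfloor$, and it has coefficient $\gamma_n$. This proves the asymptotic formula, with $\theta_0=\theta/100$.

For the last assertion, use Proposition~\ref{TypeOne} with $d=1$. Up to a power saving on $q^{5n/6}$, we find that $n$ times the error in \eqref{OneClass} is
\[
\sum_{u^3=1/q}B(u)(q^2u)^N\Big(1-u-\frac q{q-1}\prod_P\lambda(u^{\deg P})\Big).
\]
The last factor is $-u+O(q^{-2/3})$, with an absolute implied constant, so it is nonzero for large $q$. The three characters of $\Z/3\Z$ are linearly independent. Hence the sum is a nonzero constant multiple of $q^{5n/6}$ along at least one residue class of $N$ modulo $3$.
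\end{proof}

\begin{thebibliography}{HMW}

\bibitem[Ad]{Ad} J.~F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. \textbf{62} (1966), 365--377.

\bibitem[Ah]{Ah} V. Ahlquist, \emph{On the counting function of cubic function fields}, arXiv:2504.12160.

\bibitem[BST]{BST} M. Bhargava, A. Shankar, and J. Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. \textbf{193} (2013), 439--499.

\bibitem[BM]{BM} N. Boston and N. Markin, \emph{The fewest primes ramified in a $G$-extension of $\mathbb Q$}, Ann. Sci. Math. Qu\'ebec \textbf{33} (2009), 145--154.

\bibitem[Br]{Br} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007), 317--345.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[ES]{ES} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.

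\bibitem[ETW]{ETW} J. Ellenberg, T. Tran, and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh, and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016), 729--786.

\bibitem[FV]{FV} M. Fried and H. V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. \textbf{290} (1991), 771--800.

\bibitem[HMW]{HMW} Z. Himes, J. Miller, and J. Wilson, \emph{Representation stability for ordered Hurwitz spaces}, preprint, 2025.

\bibitem[Kr]{Kr} H. Krause, \emph{The stable derived category of a noetherian scheme}, Compos. Math. \textbf{141} (2005), 1128--1162.

\bibitem[Ku]{Ku} M. Kural, \emph{The geometry of secondary terms in arithmetic statistics}, arXiv:2504.17909.

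\bibitem[LL1]{LL1} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem[LL2]{LL2} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068.

\bibitem[Ma1]{Ma1} Z.~Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb F_q[t]$}, arXiv:2606.26440.

\bibitem[Ma2]{Ma2} Z.~Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\mathbb F_q[t]$}, arXiv:2611.23721.

\bibitem[Ne]{Ne} A. Neeman, \emph{The $t$-structures generated by objects}, Trans. Amer. Math. Soc. \textbf{374} (2021), 8161--8175.

\bibitem[RW]{RW} O. Randal-Williams, \emph{A chromatic approach to homological stability}, arXiv:2508.20629.

\bibitem[Ro]{Ro} D. Roberts, \emph{Density of cubic field discriminants}, Math. Comp. \textbf{70} (2001), 1699--1705.

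\bibitem[Sh]{Sh} M. Shusterman, \emph{The tamely ramified geometric quantitative minimal ramification problem}, arXiv:2211.16983.

\bibitem[TT]{TT} T. Taniguchi and F. Thorne, \emph{Secondary terms in counting functions for cubic fields}, Duke Math. J. \textbf{162} (2013), 2451--2508.

\bibitem[Wo]{Wo} M.~M. Wood, \emph{Parametrizing quartic algebras over an arbitrary base}, Algebra Number Theory \textbf{5} (2011), 1069--1094.

\bibitem[Zh]{Zh} Y. Zhao, \emph{On sieve methods for varieties over finite fields}, Ph.D. thesis, University of Wisconsin--Madison, 2013.

\end{thebibliography}

\end{document}
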